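\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\cU{\mathcal U}
\newcommand\cV{\mathcal V}
\newcommand\cW{\mathcal W}
\newcommand\fd{\mathfrak d}
\newcommand\fM{\mathfrak M}
\newcommand\bk{\mathbf k}
\newcommand\Aut{\operatorname{Aut}}
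\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\ch{\operatorname{ch}}
\newcommand\pt{\mathrm{pt}}
\newcommand\trop{\mathrm{trop}}

\title[Quantum scattering on K3 surfaces]{Quantum scattering on K3 surfaces and sheaves on a type II degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $q$-refined Kontsevich--Soibelman scattering diagram of an integral affine sphere with $24$ focus-focus singularities computes refined Donaldson--Thomas invariants. The objects counted are semistable complexes on a projective Calabi--Yau 3-fold, supported on a type II degeneration of K3 surfaces. The result holds for generic periods in an open subset of the $20$-dimensional space of periods.

After the substitution $q=e^{i\hbar}$, these Donaldson--Thomas invariants become generating series of higher genus disc invariants, assembled from log Gromov--Witten invariants. This extends the sheaves/Gromov--Witten correspondence from log Calabi--Yau surfaces to a compact base.
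\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Statements of results}
The base of a generic Lagrangian torus fibration on a K3 surface is an integral affine sphere with $24$ focus-focus singularities, which we call nodes. Kontsevich and Soibelman \cite{KS06} attached a scattering diagram to such a sphere and observed that it has a $q$-deformation. By Bousseau \cite{Bou19,Bou20}, each vertex of the $q$-deformed diagram is governed by higher genus log Gromov--Witten invariants. We identify moduli spaces that are counted by the diagram as a whole.

Let $X$ be the K3-fibered projective Calabi--Yau 3-fold of Section~\ref{s:threefold}. It has a fiber $X_0$ which is the union of $\PP^2$ and of the blow-up of $\PP^2$ at $18$ points, glued along a cubic curve. Let $\cD$ be the category of complexes on $X$ supported on $X_0$. Its Grothendieck group $\Lambda$ has rank $22$, and the radical $\Lambda_0$ of the Euler form has rank $20$. To a generic period $\varpi\colon\Lambda_0\to\R$ in a certain open set we attach an affine sphere $B$ with $24$ nodes. The points $p$ of $B$ are extensions $R_p\colon\Lambda\to\R$ of $\varpi$.

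\begin{ithm}\label{thmA}
For every point $p\in B$ other than a node, there is a Bridgeland stability condition on $\cD$ whose central charge has real part $R_p$. The categories $\cW_p$ of semistable objects of phase $\frac12$ glue over the complement of the nodes. At a node, the only stable object of phase $\frac12$ is a spherical object.
\end{ithm}

\begin{ithm}\label{thmB}
The Hamiltonians of the rays through $p$ of the quantum scattering diagram of $B$ are the generating series of the refined Donaldson--Thomas invariants of $\cW_p$. Equivalently, with $q=e^{i\hbar}$, these invariants are the generating series of the higher genus disc invariants of $B$.
\end{ithm}

\begin{ithm}\label{thmC}
The refined counts of one-dimensional stable sheaves of Euler characteristic $1$ on $X$, in every fiber class of non-zero degree on the components of $X_0$, are explicit finite sums of products of generating series of higher genus log Gromov--Witten invariants of surfaces.
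\end{ithm}

The exact statements are Theorems~\ref{t:stab}, \ref{t:main} and~\ref{t:curves}.

These results have three limitations. First, the period is generic and the sphere is long, in the sense of Section~\ref{ss:sphere}. Second, classes in $\Lambda_0$, which correspond to closed curves rather than discs, are not treated. Third, the higher genus disc invariants are \emph{defined} by a gluing formula from log Gromov--Witten invariants. In genus zero, this is the weighted count of tropical discs which Lin \cite{Lin} identified with open Gromov--Witten invariants on the base of an elliptic K3 surface. We do not construct moduli spaces of bordered curves, and we do not identify $B$ with the base of a particular elliptic fibration.

\subsection*{Context and motivations}

\subsubsection*{\textbf{GW}}
The tropical vertex of Gross, Pandharipande and Siebert \cite{GPS} describes one vertex of a scattering diagram in terms of rational curves. Its $q$-deformation is described by refined tropical curves \cite{FS} and by curves of all genera \cite{Bou20}. On a sphere no ray can escape to infinity. The rays keep returning and scattering, and the diagram is not a deformation of a single vertex.

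\subsubsection*{\textbf{DT}}
A vertex whose incoming rays are quantum dilogarithms lying in a half-plane computes Donaldson--Thomas (DT) invariants of an acyclic quiver; see \cite{Bri17} and \cite[\S8.5]{Bou20}. The closest predecessor of the present paper is Bousseau's identification of the scattering diagram of $\PP^2$ relative to a cubic with a diagram of stability conditions on $\PP^2$ \cite{Bou22,Bou23}; see also \cite{Gra,BDLP}. There the base is a plane with three nodes. Our sphere consists of two truncated copies of this plane joined through $18$ further nodes, and we use the coordinates of \cite{Bou22} on each copy. The method of following rays backwards until they reach a singularity is the attractor flow of \cite{KS14}.

\subsubsection*{\textbf{K3}}
Doran, Harder and Thompson \cite{DHT} proposed that a degeneration with two components is mirror to a fibration over a sphere glued from two discs. Kachru, Tripathy and Zimet \cite{KTZ} interpret the discs of a K3 surface as BPS states of a little string theory, whose degeneracies should determine the Ricci-flat metric. String dualities then lead one to expect a DT description of these discs. Theorem~\ref{thmB} gives such a description.

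\subsubsection*{\textbf{Stability}}
Stability conditions on K3 fibrations were studied in \cite{Tod} for smooth fibers and in \cite{GST} for integral fibers. In those cases the Euler form vanishes on objects supported on fibers, so nothing scatters. We use the tilting construction of \cite{Bri08,AB}. The order three symmetry at the poles of $B$ is the one of local $\PP^2$ \cite{BM}. The principle that a heart should depend only on one real part of the central charge is developed in \cite{Li}.

\subsection*{Comments on the proof}
There are three ingredients.

The first is a Bogomolov inequality on $X_0$ (Lemma~\ref{l:bog}). Its error term on one component is bounded by the rank on the other component. This is what allows us to reach the nodes.

The second is a criterion for two hearts with the same real part to coincide (Proposition~\ref{p:compare}). It glues the categories $\cW_p$ across a change of polarization, a spherical twist and a flop, by one argument which does not deform stability conditions.

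The third is a decomposition of $B$ into six polygons, on each of which the imaginary part of the central charge is constant. After a correction, these imaginary parts are the slopes of a multivalued convex function. This forces the backward flow to terminate.

\subsection*{Plan of the paper}
Section~\ref{s:threefold} describes the 3-fold, and Section~\ref{s:sphere} the sphere and its disc invariants. The results are stated in Section~\ref{s:main}. Sections~\ref{s:stab} and~\ref{s:glue} prove Theorem~\ref{thmA}. Section~\ref{s:end} proves Theorem~\ref{thmB}, and Section~\ref{s:curves} proves Theorem~\ref{thmC}.

\section{A type II degeneration}\label{s:threefold}

\subsection{The 3-fold}
Let $f$ define a smooth plane cubic and let $g_1,\dots,g_4$ be general sextics. The equation
\[ w^2=f^2+zg_1+z^2g_2+z^3g_3+z^4g_4 \]
defines a double cover $\overline X$ of $\PP^2\times\PP^1$ with trivial canonical class. Its singularities are the $18$ ordinary double points $z=w=f=g_1=0$. Its fiber over $z=0$ is a union of two planes.

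Blowing up one of these planes gives a projective small resolution $X$. The fiber of $X$ over $0$ is $X_0=S_1\cup S_2$, where $S_1=\PP^2$, and $S_2$ is $\PP^2$ blown up at $18$ points, with exceptional curves $C_1,\dots,C_{18}$. The two components meet transversally along the cubic $E$. Let $H$ be the pullback of the class of a line. On $S_2$ we have $E=3H-\sum C_i$ and $E^2=-9$. We write $\cO(n)$ for $\cO_{S_1}(n)$, and $\Omega^1$ for the cotangent bundle of $S_1$.

Blowing up the other plane gives the flop $X^+$ of $X$ along the $C_i$. The covering involution identifies $X^+$ with $X$. So every construction on $X$ has a copy on $X^+$, which we mark by a superscript $+$. Note that $S_2^+$ is the strict transform of $S_1$.

\subsection{Charges}
For a closed subset $Z$, let $D^b_Z(X)\subset D^b(X)$ be the subcategory of complexes supported on $Z$. Put $\cD=D^b_{X_0}(X)$ and $\Lambda=K(\cD)$. From now on, a sheaf is a coherent sheaf on $X$ supported set-theoretically on $X_0$.

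By d\'evissage and localization, $\Lambda$ is obtained from $K(S_1)\oplus K(S_2)$ by identifying the two classes of $\cO_E$ and the two classes $\pt$ of a point. It is free of rank $22$. We define homomorphisms $r_1,r_2,d,\delta\colon\Lambda\to\Z$ by
\[
\begin{array}{c|cccc}
 & r_1&r_2&d&\delta\\ \hline
K(S_1)&\operatorname{rk}&0&H\cdot c_1&E\cdot c_1\\
K(S_2)&0&\operatorname{rk}&H\cdot c_1&9\operatorname{rk}-E\cdot c_1
\end{array}
\]
and we set $r=r_1+r_2$ and $\rho=r_1-r_2$. The \emph{boundary} of $\gamma\in\Lambda$ is $\partial\gamma=(\rho(\gamma),\delta(\gamma))\in\Z^2$. For $F\in\cD$, the difference $[F]-[F(S_1)]$ is the pushforward of a class on $E$ with rank and degree $\partial F$.

The Euler form of $X$ on $\Lambda$ is
\[ \langle\gamma,\gamma'\rangle=\rho(\gamma)\delta(\gamma')-\delta(\gamma)\rho(\gamma')\,. \]
Indeed, for vector bundles $F,G$ on the same component we have $\chi_X(F,G)=\chi_E(F|_E,G|_E)$. For $F$ on $S_1$ and $G$ on $S_2$ we have $\chi_X(F,G)=-\chi_E(F|_E,G(E)|_E)$.

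The radical of this form is $\Lambda_0=\ker\partial$, of rank $20$. The sublattices $\Lambda_0$ and $K(S_1)$ span $\Lambda_\Q$ and intersect in $\Z\,\pt$.

\subsection{Equivalences}\label{ss:equiv}
Let $\tau$ be the tensor product with $\cO_X(-S_1)$. It fixes $\Lambda_0$ and acts on $K(S_1)$ as the tensor product with $\cO(3)$.

For $n\in\Z$, consider the Beilinson triple
\[ (\Sigma^n_1,\Sigma^n_2,\Sigma^n_3)=\big(\cO(n+1),\ \Omega^1(n+2)[1],\ \cO(n)[2]\big)\,. \]
Their classes add up to $\pt$. They are the simple objects of a finite length heart $\cS_n$ of a bounded t-structure on $D^b_{S_1}(X)$; see \cite{Bri05}. Let $T_n$ be the spherical twist \cite{ST} by $\cO(n)$. It is the identity away from $S_1$, and it acts on $\Lambda$ by $\gamma\mapsto\gamma-\langle\cO(n),\gamma\rangle[\cO(n)]$. The Euler sequence and its dual give
\begin{equation}\label{e:cyc}
T_n(\Sigma^n_1,\Sigma^n_2,\Sigma^n_3)=(\Sigma^{n-1}_2,\Sigma^{n-1}_3,\Sigma^{n-1}_1)\,.
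\end{equation}
In particular $T_0T_1T_2=\tau^{-1}$ on $\Lambda$.

For $\bk\in\Z^{18}$, the objects $\cO_{C_i}(k_i-1)$ and $\cO_{C_i}(k_i-2)[1]$ are the simple objects of a finite length heart $\cS_\bk$ on $D^b_{\bigcup C_i}(X)$ \cite{Bri02,VdB}. Let $\pi,\pi^+$ be the maps from the common blow-up of $X$ and $X^+$, whose exceptional quadrics we call $D_i$. Define
\[ \Psi_\bk=R\pi^+_*\Big(L\pi^*(-)\otimes\cO\big(\textstyle\sum k_iD_i\big)\Big)\colon D^b(X)\to D^b(X^+)\,. \]
Since $\pi^{+*}S_2^+=\pi^*S_1+\sum D_i$, we have
\begin{equation}\label{e:flopper}
\Psi_\bk(F(aS_1))=\Psi_{\bk-(a,\dots,a)}(F)(aS_2^+)\,.
\end{equation}
The functor $\Psi_0$ is the Bondal--Orlov equivalence \cite{BO}. It sends the relative tilting bundle $\cO_X\oplus\cO_X(-S_1)$ to $\cO_{X^+}\oplus\cO_{X^+}(-S_2^+)$, and so it matches the corresponding simple modules. By \eqref{e:flopper}, locally over $\overline X$ the functor $\Psi_\bk$ differs from $\Psi_0$ only by line bundles. Hence $\Psi_\bk$ is an equivalence, it is the identity away from the $C_i$, and
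\begin{equation}\label{e:flopsimple}
\Psi_\bk\,\cO_{C_i}(k_i-1)=\cO_{C^+_i}(-k_i-1)[1]\,,\qquad
\Psi_\bk\,\cO_{C_i}(k_i-2)[1]=\cO_{C_i^+}(-k_i)\,.
\end{equation}

Let $\bk'$ be obtained from $\bk$ by adding $1$ to $k_i$. The restriction sequence for $D_i$, with $c_1(F)\cdot C_i=\rho(F)$, gives
\begin{equation}\label{e:flopmon}
\Psi_{\bk'}(\gamma)=\Psi_\bk\big(\gamma-\rho(\gamma)[\cO_{C_i}(k_i-1)]\big)\,.
\end{equation}
Writing $|\bk|=\sum k_i$, we obtain
\begin{equation}\label{e:flopcharge}
(r_1^+,r_2^+,d^+)\circ\Psi_\bk=(r_2,r_1,d)\,,\qquad \delta^+\circ\Psi_\bk=-\delta+(9-|\bk|)\rho\,.
\end{equation}
The first identity holds because $r_1,r_2,d$ can be computed away from the $C_i$. For $\bk=0$, the second follows from $\delta=\langle\cO_{S_1},-\rangle$ and $\Psi_0[\cO_{S_1}]=[\cO_{S_2^+}]$. For general $\bk$ it follows from \eqref{e:flopmon}.

\section{Scattering on an affine K3 surface}\label{s:sphere}

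\subsection{The sphere}\label{ss:sphere}
Fix $\varpi_*\colon\Lambda_0\to\R$ with $\varpi_*(\pt)=-1$. Let $R_*$ be its extension to $\Lambda$ which equals $-\ch_2$ on $K(S_1)$. The \emph{period} is $\varpi=\varpi_*+Lr_2|_{\Lambda_0}$. We assume throughout that
\begin{center}
\emph{$\varpi$ is injective, and $L\in\R$ is sufficiently large in terms of $\varpi_*$.}
\end{center}
All lower bounds on $L$ will be locally uniform in $\varpi_*$. Up to scaling, $\varpi$ is therefore any generic point of a non-empty open subset of $\Hom(\Lambda_0,\R)\simeq\R^{20}$.

The extensions of $\varpi$ to $\Lambda$ form an integral affine plane. We write them as
\[ R_p=R_*+Lr_2+\tfrac x3\,\delta+y\rho\,,\qquad p=(x,y)\,. \]
On $K(S_1)$ we have $R_p=yr+xd-\ch_2$. Since $\varpi$ is injective, $\partial$ embeds the lattice $\Gamma_p=\ker R_p$ in $\Z^2$. A class $\gamma$ defines a tangent vector $v(\gamma)=(-3\rho(\gamma),\delta(\gamma))$, characterized by
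\begin{equation}\label{e:v}
R_{p+v(\gamma)}=R_p+\langle-,\gamma\rangle\,.
\end{equation}
The equivalences of Section~\ref{ss:equiv} act on these planes by integral affine maps. For example $\tau(x,y)=(x+3,y-3x-\frac92)$.

\subsubsection*{The equator}
Put $\xi_i=R_*(\cO_{C_i}(-1))$ and $k_i(x)=\lceil\xi_i-x/3\rceil$. Away from the vertical lines $\xi_i-x/3\in\Z$, the function $R_p$ is negative on the simple objects of $\cS_{\bk(x)}$. Define $p^+=(x^+,y^+)$ by
\[ R^+_{p^+}=R_p\circ\Psi_{\bk(x)}^{-1}\,. \]
By \eqref{e:flopmon}, the point $p^+$ lies in a fixed plane and depends continuously on $p$. The period of this plane is $\varpi_*^++Lr_2^+$, with $\varpi_*^+$ independent of $L$. By \eqref{e:flopcharge}, the sum $x^++x$ is a constant independent of $L$, and $y^++y=L+O(1)$ for bounded $x$. By \eqref{e:flopper}, the map $p\mapsto p^+$ turns $\tau$ into $(\tau^+)^{-1}$.

The \emph{equator} is the graph of a continuous piecewise affine function $h$ with
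\begin{equation}\label{e:h}
6h'(x)=2\lfloor x\rfloor+2\lfloor x^+\rfloor-7+|\bk(x)|+\eta\,.
\end{equation}
We have $h'(x+3)=h'(x)-3$. Hence there is a unique constant $\eta$, independent of $L$, for which the equator is invariant under $\tau$, and we choose this one. We take $h(0)$ generic and within distance $1$ of $L/2$.

The points of the equator where some $\xi_i-x/3$ is an integer are the \emph{flop nodes}. By genericity, at such a point $\Gamma_p$ is generated by $[\cO_{C_i}(k_i(x)-1)]$. In particular there are $18$ flop nodes modulo $\tau$, and at none of them is $x$ or $x^+$ an integer.

\subsubsection*{The polygons}
Put $\theta^n_j(p)=-R_p(\Sigma^n_j)$, so that $\theta^n_1+\theta^n_2+\theta^n_3=1$. Define
\[ P_n=\{\,n\leqslant x\leqslant n+1\,,\quad \theta_2^n\geqslant\theta^n_1\,,\quad \theta_2^n\geqslant\theta^n_3\,,\quad y\leqslant h(x)\,\}\,. \]
This is a compact polygon. It has two \emph{vertical edges}, some \emph{equatorial edges}, and two \emph{inner edges}. The inner edges join the \emph{pole} $\theta^n_1=\theta^n_2=\theta^n_3$ to the \emph{cap nodes} $o_n$ and $o_{n+1}$, where $o_n=(n,-n^2/2)$. For $n=0$, we have
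\[ (\theta_1,\theta_2,\theta_3)=(\tfrac12-x-y,\ \tfrac12+x+2y,\ -y) \]
and the pole is $(\frac12,-\frac13)$.

We identify $P_n$ with $P_{n+3}$ by $\tau$. We glue $P_n$ to $P_{n-1}$ by the identity along their common vertical edge, and by $T_n$ along the inner edges ending at $o_n$. The result is a disc bounded by the equator. The same construction for $X^+$, with the image of the equator under $p\mapsto p^+$, gives a second disc made of polygons $P_m^+$. We glue the two discs along the equator and call the resulting sphere $B$. It is the union of six polygons. Let $B^\circ$ be the complement of its $3+3+18$ nodes.

By \eqref{e:cyc}, the three sectors at a pole tile a neighborhood of a point of the plane, and the monodromy of $\Lambda$ around the pole is trivial. So $B^\circ$ is an integral affine surface carrying a local system $\Lambda$, on which $R_p$, $\Gamma_p$ and $v$ are defined.

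Each node lies in two polygons. Together they form a neighborhood of a point of the plane minus a wedge, and the sides of the wedge are identified by the transvection $T_n$ or \eqref{e:flopmon}. The nodes are therefore focus-focus singularities.

The \emph{vanishing object} $V$ at a node of $P_n$ is
\[ \cO(n)[1]\ \text{ at } o_n\,,\qquad \cO(n+1)\ \text{ at } o_{n+1}\,,\qquad \cO_{C_i}(k_i(x)-1)\ \text{ at a flop node}. \]
The vector $v(V)$ is monodromy invariant and points into $P_n$. The same definitions apply to $P^+_m$.

\subsection{Area}
To the polygon $P=P_n$ we attach the homomorphisms
\[ M_P=M_n=5d-\delta-(2n+1)\rho\,,\qquad A_P=M_n+\eta r_2\,, \]
and similarly for $P_m^+$, with the same $\eta$. On $K(S_1)$ we have $M_n=2d-(2n+1)r$. These definitions are compatible with $\tau$, and $M_P(V)=A_P(V)=1$ for every vanishing object $V$.

\begin{lem}\label{l:convex}
Let $p\in B^\circ$ and $0\neq\gamma\in\Gamma_p$. Among the polygons $P$ containing $p$, the number $A_P(\gamma)$ is minimal exactly for those containing $p-\epsilon v(\gamma)$, and maximal exactly for those containing $p+\epsilon v(\gamma)$, for small $\epsilon>0$.
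\end{lem}

\begin{proof}
Let $P$ and $P'$ share an edge. We claim that $A_{P'}(\gamma)-A_P(\gamma)$ is a fixed positive multiple of the derivative along $v(\gamma)$ of an affine function $\phi$ which vanishes on the edge and is positive on the side of $P'$.

For a vertical edge, take $P=P_n$, $P'=P_{n-1}$ and $\phi=n-x$. The difference is $2\rho$ and the derivative is $3\rho$.

For an inner edge, take the same polygons and $\phi=\theta_1^n-\theta_2^n$. Both quantities vanish on $\Lambda_0$. On the three objects $\Sigma_j^n$, the difference takes the values $(-1,-1,2)$ by \eqref{e:cyc}. The derivative is $\langle\Sigma^n_2-\Sigma_1^n,-\rangle$, which takes the values $(-3,-3,6)$.

For an equatorial edge, take $P=P_n$, $P'=P_m^+$ and $\phi=y-h(x)$. By \eqref{e:flopcharge} and \eqref{e:h}, the difference is
\[ 2\delta+(2n+2m-7+|\bk|+\eta)\rho=2(\delta+3h'\rho)\,, \]
which is twice the derivative. This proves the claim.

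It follows that, after subtracting one of them, the $A_P$ with $P\ni p$ are the linear pieces of a convex function on the tangent plane at $p$. Its domains of linearity are the tangent cones of the polygons. A convex piecewise linear function is the maximum of its pieces, and the lemma follows by evaluating it at $\pm v(\gamma)$.
\end{proof}

\subsection{Tropical discs}
A \emph{tropical disc} ending at $p\in B^\circ$ is a finite rooted tree mapped to $B$ as follows.
\begin{itemize}
\item The root is univalent and maps to $p$. Edges are oriented towards the root.
\item Each edge $e$ carries a non-zero flat section $\gamma_e$ of $\Lambda$ on which $R$ vanishes. It maps to a non-constant straight path of direction $v(\gamma_e)$, which avoids the nodes except at a leaf.
\item Each leaf maps to a node, and its edge has class $k[V]$, where $V$ is a vanishing object at this node and $k\geqslant1$.
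\item At each other vertex, the incoming edges are not all parallel, and the outgoing class is the sum of the incoming classes.
\end{itemize}
The \emph{class} of the disc is the class $\gamma\in\Gamma_p$ of its root edge.

\begin{lem}\label{l:tropfinite}
If a tropical disc of class $\gamma$ ends in $P$, then $A_P(\gamma)\geqslant1$. For each $a$, there are finitely many such discs with $A_P(\gamma)\leqslant a$ up to changing the length of the root edge, and their root edges are contained in finitely many straight paths of finite length.
\end{lem}

\begin{proof}
By Lemma~\ref{l:convex}, the area $A(\gamma_e)$ does not decrease along an edge, and it increases strictly when the edge leaves a polygon. At a vertex, the outgoing area is at least the sum of the incoming areas. So $A_P(\gamma)$ is at least the sum of the weights $k$ of the leaves.

Consider a straight path along which the area stays in $[1,a]$. Crossing an inner edge or a pole increases the area by a positive integer, so this happens at most $a$ times. Between two such crossings, the pair $\{r_1,r_2\}$ is constant and the area lies in the discrete set $(\Z+\eta r_1)\cup(\Z+\eta r_2)$. So the path changes polygon finitely often, and has finite length. Finitely many such paths cross transversally at finitely many points. We conclude by induction on the number of leaves.
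\end{proof}

Let $[k]_q=(q^{k/2}-q^{-k/2})/(q^{1/2}-q^{-1/2})$. For a tuple $w=(w_1,\dots,w_s)$ of non-zero vectors of $\Z^2$ with non-zero sum, let $N_w^\trop$ be the Block--G\"ottsche count of rational plane tropical curves having $s$ incoming ends $w_j$ on general fixed lines and one outgoing end \cite[\S6.1]{Bou20}. It equals $1$ if $s=1$, and it vanishes if $s>1$ and all $w_j$ are parallel. For an internal vertex $\nu$ of a tropical disc, let $w(\nu)$ be the tuple of boundaries of the incoming classes. We define
\[ N^\trop_p(\gamma)=\sum_{\fd}\frac1{|\Aut\fd|}\prod_{\nu}N^\trop_{w(\nu)}\prod_{\text{leaves}}\frac{(-1)^{k-1}}{k[k]_q}\,, \]
where the sum is over the finitely many tropical discs $\fd$ of class $\gamma$ ending at $p$.

Put $N_p^-(\gamma)=N_p^\trop(\gamma)$ and $N_p^+(\gamma)=N^\trop_{p+\epsilon v(\gamma)}(\gamma)$ for small $\epsilon>0$. Removing the last vertex gives
\begin{equation}\label{e:vertex}
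N_p^+(\gamma)=\sum_{s\geqslant1}\frac1{s!}\sum_{\gamma_1+\dots+\gamma_s=\gamma}N^\trop_{(\partial\gamma_1,\dots,\partial\gamma_s)}\prod_{j=1}^sN_p^-(\gamma_j)\,.
\end{equation}

Let $|w|$ denote the divisibility of $w\in\Z^2$. We use the twisted quantum torus, with product $\hat x^\gamma\hat x^{\gamma'}=(-q^{1/2})^{\langle\gamma,\gamma'\rangle}\hat x^{\gamma+\gamma'}$. The elements $(-1)^{|\partial\gamma|}\hat x^\gamma$ multiply as in the untwisted quantum torus \cite[\S8.3]{Bou20}. For a ray $\ell$ of $\Gamma_p$, the incoming and outgoing Hamiltonians are
\[ \hat H^\mp_\ell=\sum_{\gamma\in\ell}\frac{(-1)^{|\partial\gamma|}N_p^\mp(\gamma)}{q^{1/2}-q^{-1/2}}\,\hat x^\gamma\,. \]
All rays that occur lie in the half-plane $A_P>0$. By \cite{FS} and \cite[\S6.3]{Bou20}, the relations \eqref{e:vertex} are equivalent to
\begin{equation}\label{e:consistent}
\prod_\ell^{\rightarrow}\exp\hat H_\ell^-=\prod_\ell^{\leftarrow}\exp\hat H^+_\ell\,.
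\end{equation}
On the left, $\gamma$ precedes $\gamma'$ when $\langle\gamma,\gamma'\rangle>0$, and on the right the order is reversed. (The cited proof treats incoming monomials whose coefficients have square zero. This implies the statement for arbitrary incoming coefficients, by polarization.)

Thus the $N_p^\trop(\gamma)$ are the coefficients of the consistent diagram generated by two quantum dilogarithm rays at each node. This is the quantum scattering diagram of $B$.

\subsection{Higher genus disc invariants}
Let $N_{g,w}$ be the genus $g$ log Gromov--Witten invariant of a toric surface with contact orders $-w_1,\dots,-w_s,\sum w_j$, where the first $s$ contact points are fixed and $(-1)^g\lambda_g$ is inserted \cite[\S4.2]{Bou20}. We define rational numbers $N_g(p,\gamma)$ by
\begin{multline}\label{e:disc}
\sum_{g\geqslant0}N_g(p,\gamma)\hbar^{2g-1}=\sum_\fd\frac1{|\Aut\fd|}\prod_{e\neq\text{root edge}}|\partial\gamma_e|\\
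\times\prod_\nu\Big(\sum_{g\geqslant0}N_{g,w(\nu)}\hbar^{2g-1+s(\nu)}\Big)\prod_{\text{leaves}}\frac{(-1)^{k-1}}{2k\sin(k\hbar/2)}\,,
\end{multline}
where $s(\nu)$ is the number of incoming edges at $\nu$. This has the shape of the degeneration formula of \cite[\S5]{Bou20}. The factor at a leaf is the contribution of the degree $k$ covers of an exceptional curve.

The correspondence theorem of \cite{Bou19} states that, for $q=e^{i\hbar}$,
\[ \prod_j|w_j|\cdot\sum_gN_{g,w}\hbar^{2g-1+s}=N_w^\trop\,\big(2\sin(\hbar/2)\big)^{s-1}\,. \]
Therefore
\begin{equation}\label{e:gwtrop}
N_p^\trop(\gamma)=2\sin(\hbar/2)\sum_{g\geqslant0}N_g(p,\gamma)\hbar^{2g-1}\,.
\end{equation}

\section{Main results}\label{s:main}

\subsection{Semistable objects}
A \emph{polarization} is a homomorphism $M\colon\Lambda\to\R$ whose restriction to each $K(S_i)$ has the form $\omega_i\cdot c_1-\beta_i\operatorname{rk}$, with $\omega_i$ a real ample class and $\beta_i\in\R$. Polarizations form an open convex cone in the hyperplane $M(\pt)=0$. We will use the family
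\[ M_{s,t,u}=d-t\delta-(1-3t)s\rho+ur_2\,,\qquad 0<t<\tfrac13\,. \]
It restricts to $(1-3t)(d-sr)$ on $K(S_1)$. On $S_2$ it has $\omega_2=H+tE$, which is ample and satisfies $\omega_2^2\geqslant1$. We have $M_n=5M_{n+1/2,\,1/5,\,0}$.

A polarization defines the slope $M/r$ of pure two-dimensional sheaves. Every polarization is bounded above on the subsheaves of a given sheaf, as one sees by filtering it by sheaves on $S_1$ and $S_2$. Since the cone of polarizations is open, the subsheaves on which $M$ exceeds a given constant have finitely many classes modulo $\pt$, locally uniformly in $M$. So Harder--Narasimhan (HN) filtrations exist, and the extremal slopes $\mu^M_{\max}$ and $\mu^M_{\min}$ are continuous in $M$. For an arbitrary sheaf, $\mu^M_{\min}$ refers to its largest pure two-dimensional quotient, and is $+\infty$ if this quotient is zero.

Let $\cT_M$ consist of the sheaves with $\mu^M_{\min}>0$. Let $\cF_M$ consist of $0$ and the pure two-dimensional sheaves with $\mu^M_{\max}\leqslant0$. Tilting at this torsion pair gives a heart $\cB_M=\langle\cF_M[1],\cT_M\rangle$ of $\cD$.

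For a polygon $P$, put
\[ \sigma_{P,p}=(R_p+iM_P,\ \cB_{M_P})\,. \]
Let $\cW_{P,p}$ be the category of objects $F\in\cB_{M_P}$ such that $R_p(F)=0$ and $R_p(F')\geqslant0$ for all subobjects $F'$. For $P=P_m^+$, these definitions are made on $X^+$.

\begin{thm}\label{t:stab}
Let $P$ be a polygon of $B$.
\begin{enumerate}
\item For $p$ in a neighborhood of $P$ in its plane, $\sigma_{P,p}$ is a Bridgeland stability condition with the support property on $\Lambda$, and $\cW_{P,p}$ is its category of semistable objects of phase $\frac12$.
\item If $p\in B^\circ$ lies on an edge shared by $P$ and $P'$, then the equivalence which defines the gluing along this edge maps $\cW_{P,p}$ onto $\cW_{P',p}$.
\item If $p\in P$ is a node with vanishing object $V$, then the objects of $\cW_{P,p}$ are the $V^{\oplus k}$.
\end{enumerate}
\end{thm}

We may thus write $\cW_p$ for $p\in B^\circ$. This is an abelian category of finite length, because $M_P$ is a positive integer on its non-zero objects. For $\gamma\in\Gamma_p$, let $\fM_p(\gamma)$ be the set of objects of $\cW_p$ of class $\gamma$. Let $\fM_p^\pm(\gamma)$ be the subset of those $F$ such that $\pm\langle F',F\rangle\geqslant0$ for all subobjects $F'$ in $\cW_p$. By Lemma~\ref{l:walls} below, these are the semistable objects at $p\pm\epsilon v(\gamma)$. If $\Gamma_p$ has rank one, the three sets coincide.

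\subsection{Donaldson--Thomas invariants}
Let $\fM$ be the algebraic stack of objects of $D^b(X)$ without negative self-extensions \cite{Lie}. We call a set of such objects \emph{constructible} if it is the image of a stack of finite type over $\C$. It is then a finite disjoint union of locally closed substacks of finite type. All stacks below have affine stabilizers.

An \emph{integration map} assigns a series $I(Y)\in\Q(\!(q^{-1/2})\!)$ to each stack $Y$ of finite type over $\C$ with a morphism to $\fM$, in such a way that:
\begin{enumerate}
\item[(I1)] $I$ is additive over finite stratifications, and invariant under morphisms over $\fM$ which are equivalences on groupoids of $\C$-points.
\item[(I2)] Suppose $Y_1,Y_2$ parametrize objects of classes $\gamma_1,\gamma_2$ in one heart of $\cD$. Let $Y_1*Y_2$ be the stack of extensions $0\to F_1\to F\to F_2\to0$, mapped to $\fM$ by $F$. Then
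\[ I(Y_1*Y_2)=(-q^{1/2})^{\langle\gamma_1,\gamma_2\rangle}I(Y_1)I(Y_2)\,. \]
\item[(I3)] If $V$ is spherical, then $I(\{V^{\oplus k}\})=(-q^{1/2})^{k^2}/\prod_{j=0}^{k-1}(q^k-q^j)$.
\end{enumerate}

DT theory provides an integration map, as predicted in \cite{KS08}. The stack $\fM$ has an orientation compatible with direct sums \cite{JU}, and so it carries the DT sheaf $\varphi$ of \cite{BBBJ}, which is a monodromic mixed Hodge module. Let $I(Y)$ be the weight series of $H^*_c(Y,\varphi|_Y)$, with the convention that $\mathbb L^{1/2}$ has weight series $-q^{1/2}$. Then (I1) is a general property of compactly supported cohomology, and (I3) holds because $\fM$ is the smooth stack $BGL_k$ near $V^{\oplus k}$.

Property (I2) follows by base change from the integral isomorphism of Descombes \cite[Theorem~1.2]{Des} and Kinjo--Park--Safronov \cite[Theorem~B]{KPS}. This states that, on an oriented d-critical stack which is quasi-separated with affine stabilizers, pulling back $\varphi$ to the stack of filtered objects and pushing it forward with compact supports to the stack of graded objects gives the DT sheaf of the latter, multiplied by $\mathbb L^{\mathrm{Ind}/2}$. For a two-step filtration, the index is $-\chi(F_2,F_1)=\langle\gamma_1,\gamma_2\rangle$, and the DT sheaf of the graded stack is $\varphi\boxtimes\varphi$.

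We only use (I1)--(I3). These properties are preserved when $I$ is transported by a Fourier--Mukai equivalence, so we never need to compare orientations.

Provided the sets $\fM^\pm_p(\gamma)$ are constructible, the \emph{refined DT invariants} $\overline\Omega^\pm_p(\gamma)$ are defined by
\[ 1+\sum_{\gamma\in\ell}I(\fM_p^\pm(\gamma))\,\hat x^\gamma=\exp\Big(-\sum_{\gamma\in\ell}\frac{\overline\Omega_p^\pm(\gamma)}{q^{1/2}-q^{-1/2}}\,\hat x^\gamma\Big) \]
for each open ray $\ell$ of $\Gamma_p$.

\subsection{Statement}

\begin{thm}\label{t:main}
Let $p\in B^\circ$ and $0\neq\gamma\in\Gamma_p$. The sets $\fM_p(\gamma)$ and $\fM_p^\pm(\gamma)$ are constructible, and for every integration map we have
\[ \overline\Omega_p^\pm(\gamma)=(-1)^{|\partial\gamma|+1}N_p^\pm(\gamma)\,. \]
In particular these invariants are rational functions of $q^{1/2}$, and for $q=e^{i\hbar}$,
\[ \overline\Omega^-_p(\gamma)=(-1)^{|\partial\gamma|+1}\,2\sin\Big(\frac\hbar2\Big)\sum_{g\geqslant0}N_g(p,\gamma)\,\hbar^{2g-1}\,. \]
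\end{thm}

\subsection{Examples}
\subsubsection{Lines}
In $P_0$, the rays of $\cO[1]$ and $\cO(1)$ meet at $(\frac12,0)$ with multiplicity $3$. The resulting disc contributes $q+1+q^{-1}$. This is the refined invariant of the plane of lines in $S_1$.

\subsubsection{Curves on both components}
Suppose that $P_0$ has a flop node with $0<x<\frac12$, belonging to the curve $C_i$. Its ray descends and meets the ray of $\cO[1]$ with multiplicity $1$. The new ray then meets the ray of $\cO(1)$ with multiplicity $2$. This disc contributes $-(q^{1/2}+q^{-1/2})$. This is the refined invariant of the $\PP^1$ of connected curves formed by $C_i$ and a line of $S_1$.

\section{Stability conditions}\label{s:stab}

By symmetry and periodicity, it is enough to consider the polygons $P_n$ with $n$ in a bounded range.

\subsection{A Bogomolov inequality}
Let $R\colon\Lambda\to\R$ be a homomorphism and $M$ a polarization. We call $(R,M)$ \emph{admissible} if $R(\pt)<0$, and $R(G)>0$ for every $M$-semistable pure two-dimensional sheaf $G$ with $M(G)=0$. This condition is unchanged by rescaling $R$ or $M$ by positive numbers.

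For $\mu\in\R$ with nearest integer $n$, put $\psi(\mu)=n\mu-\frac12n^2-\frac12|\mu-n|$. This function is continuous and piecewise affine. Every slope semistable torsion-free sheaf $G$ of slope $\mu$ on $\PP^2$ satisfies
\begin{equation}\label{e:LP}
\ch_2(G)\leqslant\psi(\mu)\operatorname{rk}G\,.
\end{equation}
To see this, twist $G$ so that $|\mu|\leqslant\frac12$. Then $G(-1)$ and $G(-2)$ have no $H^0$ and no $H^2$. Their Euler characteristics, which are $\ch_2(G)\pm\frac12\deg G$, are therefore nonpositive.

\begin{lem}\label{l:bog}
Let $M$ be a polarization whose restriction to $K(S_1)$ is proportional to $d-sr$. Then $(R_p,M)$ is admissible whenever
\[ y+xs>\psi(s)\qquad\text{and}\qquad y<L-C\,. \]
The constant $C$ is independent of $y$ and $L$. It can be chosen uniformly when $R_*,x,s,\beta_2$ stay bounded and $\omega_2$ stays in a compact subset of $\{\omega^2>0\}$.
\end{lem}

\begin{proof}
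It suffices to treat an $M$-stable sheaf $G$ with $M(G)=0$. The coordinate $z$ on the base acts on $G$ by a nilpotent endomorphism, which vanishes by stability. So $G$ is an $\cO_{X_0}$-module.

Let $G_i'\subset G$ be the largest subsheaf supported on $S_i$. Put $G_1=G/G_2'$ and $G_2=G/G_1'$. Then $G_i'\subset G_i$ are torsion-free sheaves of rank $r_i=r_i(G)$ on $S_i$. The sheaf $Q=G_1/G_1'=G_2/G_2'$ is an $\cO_E$-module. Hence $G_i(-E)\subset G_i'$, and $Q$ has rank at most $r_2$ on $E$. By stability, $M\geqslant0$ on quotients of $G_i$ and $M\leqslant0$ on subsheaves of $G_i'$.

On $S_1$, it follows that the HN slopes $\mu_j$ of $G_1$ lie in $[s,s+3]$. If $a_j$ are the corresponding ranks, then
\[ \sum_ja_j(\mu_j-s)\leqslant d(G_1)-d(G_1')\leqslant3r_2\,. \]
By \eqref{e:LP}, and since $\psi$ is Lipschitz on $[s,s+3]$, we get
\[ R_p(G_1)\geqslant\sum_ja_j\big(y+x\mu_j-\psi(\mu_j)\big)\geqslant\big(y+xs-\psi(s)\big)r_1-C_1r_2\,. \]

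On $S_2$, it follows in the same way that the $\omega_2$-slopes of the HN factors of $G_2'$ lie in $[\beta_2-\omega_2\cdot E,\,\beta_2]$. On $K(S_2)$ we have $R_p=-\ch_2+b\cdot c_1+(L-y+b_0)\operatorname{rk}$, with $b$ and $b_0$ bounded. By the Bogomolov inequality, an HN factor with $c=c_1/\operatorname{rk}$ satisfies
\[ R_p/\operatorname{rk}\ \geqslant\ -\tfrac12c^2+b\cdot c+b_0+L-y\,. \]
As $\omega_2\cdot c$ is bounded, the Hodge index theorem bounds $-\frac12c^2+b\cdot c$ from below. So $R_p(G_2')\geqslant(L-y-C_2)r_2$. Adding the two estimates gives
\[ R_p(G)\geqslant\big(y+xs-\psi(s)\big)r_1+(L-y-C_1-C_2)r_2\,. \qedhere \]
\end{proof}

For $s=n+\frac12$, we have $y+xs-\psi(s)=\frac12\theta_2^n$, which is at least $\frac16$ on $P_n$. Also $y\leqslant L/2+O(1)$ on $P_n$. Hence, for $L$ large:
\begin{enumerate}
\item[(A1)] For $p\in P_n$, the pair $(R_p,M_{n+1/2,\,t,\,u})$ is admissible for all $0<t<\frac13$ and all $u$ in any prescribed bounded interval.
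\item[(A2)] For $p\in P_n$, every pair close to $(R_p,M_n)$ is admissible. (Let $R_*$ vary in the lemma.)
\item[(A3)] For $p\in P_n$ with $y\geqslant L/5$, the pair $(R_p,M_{s,t,u})$ is admissible for all $0<t<\frac13$ and all $s,u$ in any prescribed bounded intervals.
\end{enumerate}

\subsection{Harder--Narasimhan filtrations}

\begin{lem}\label{l:HN}
If $(R,M)$ is admissible and $M$ takes integer values, then $R+iM$ is a stability function on $\cB_M$ with the HN property.
\end{lem}

\begin{proof}
This is the usual argument for surfaces. We have $M\geqslant0$ on $\cB_M$. If $M(F)=0$, then $\cH^0F$ is zero-dimensional and $\cH^{-1}F$ is zero or semistable of slope $0$. So $R(F)<0$ unless $F=0$.

By \cite[Proposition~4.10]{MS}, it remains to show that $\cB_M$ is noetherian. Let $K_1\subset K_2\subset\cdots\subset F$ be a chain. The integers $M(K_j)$ stabilize, so after passing to a quotient we may assume that they all vanish. The subsheaves $\cH^{-1}K_j\subset\cH^{-1}F$ stabilize; let $Q$ be the eventual quotient. For large $j$ we have an exact sequence
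\[ 0\to Q\to\cH^{-1}(F/K_j)\to\cH^0K_j\to\cH^0F\,, \]
in which $\cH^0K_j$ is zero-dimensional. The pure sheaf $\cH^{-1}(F/K_j)$ therefore embeds in the reflexive hull of $Q$ \cite[\S1.1]{HL}. So the length of $\cH^0K_j$ is bounded. Thus $R(K_j)$ takes finitely many values, and since it decreases at each strict inclusion, the chain stabilizes.
\end{proof}

In this situation, let $\cU\subset\cB_M$ consist of the objects all of whose non-zero quotients have $R<0$. Let $\cV$ consist of the objects all of whose subobjects have $R\geqslant0$. These are the objects with HN phases $>\frac12$ and $\leqslant\frac12$ respectively, so they form a torsion pair. Put
\[ \cA=\langle\cV[1],\cU\rangle\,,\qquad \cW=\{F\in\cV\mid R(F)=0\}\,. \]
Then $R\leqslant0$ on the heart $\cA$, with equality exactly on $\cW[1]$. In particular $\cW$ is determined by $\cA$ and $R$.

\subsection{Varying the polarization}

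\begin{lem}\label{l:path}
Let $\cC$ be a connected set of polarizations, all admissible with $R$. Let $M,M'\in\cC$ and $F\in\cB_M$.
\begin{enumerate}
\item[(a)] If $R\leqslant0$ on all quotients of $F$, then $\cH^0F\in\cT_{M'}$.
\item[(b)] If $R\geqslant0$ on all subobjects of $F$, then $\cH^{-1}F\in\cF_{M'}$.
\end{enumerate}
In particular $M'(F)\geqslant0$ if both hypotheses hold.
\end{lem}

\begin{proof}
We first show that $R\geqslant0$ on $\cF_{N'}\cap\cT_{N''}$ for all $N',N''\in\cC$. Let $G\neq0$ belong to this intersection. By continuity, there is $N\in\cC$ with $\mu_{\max}^N(G)=0$. The first HN factor of $G$ for $N$ has $R>0$ by admissibility. The quotient by this factor lies in $\cF_N\cap\cT_{N''}$ and has smaller $r$, so we conclude by induction.

(a) Suppose that $T=\cH^0F$ is not in $\cT_{M'}$. Then there is $N\in\cC$ with $\mu^N_{\min}(T)=0$. Let $G$ be the last HN factor for $N$, and let $K\in\cT_N$ be the kernel of $T\to G$. Let $K_0\subset K$ be the largest subsheaf in $\cT_M$. Then $K/K_0\in\cF_M\cap\cT_N$, so
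\[ R(T/K_0)=R(K/K_0)+R(G)>0\,. \]
But $T/K_0$ is a quotient of $F$ in $\cB_M$, which is a contradiction.

(b) Suppose that $G=\cH^{-1}F$ is not in $\cF_{M'}$. Then there is $N\in\cC$ with $\mu_{\max}^N(G)=0$. Let $K$ be the first HN factor for $N$, and let $K_0/K\subset G/K$ be the largest subsheaf in $\cT_M$. Then $K_0/K\in\cF_N\cap\cT_M$, so $R(K_0)>0$. Since $G/K_0\in\cF_M$, the object $K_0[1]$ is a subobject of $F$ in $\cB_M$. It has $R<0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:stab}(1)]
By Lemma~\ref{l:HN}, only the support property remains. Write $(R,M)=(R_p,M_n)$ and fix a norm on $\Lambda_\R$. By (A2), there is $\epsilon>0$ such that all pairs within distance $\epsilon$ of $(R,M)$ in each coordinate are admissible.

Let $F\in\cB_M$ be semistable. If $M(F)=0$, then $R'(F)<0$ whenever $\|R'-R\|\leqslant\epsilon$. So $\epsilon\|F\|\leqslant|R(F)|$.

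Otherwise put $\lambda=R(F)/M(F)$. Then $F$ satisfies both hypotheses of Lemma~\ref{l:path} for $R-\lambda M$. Let $M'$ be a polarization with $\|M'-M\|\leqslant\epsilon/(1+|\lambda|)$. On $\ker M'$, the function $R-\lambda M$ agrees with $R-\lambda(M-M')$, so $(R-\lambda M,M')$ is admissible. Hence $M'(F)\geqslant0$ for all such $M'$. This bounds the norm of $F$ modulo $\pt$ by $(M(F)+|R(F)|)/\epsilon$. Since $R(\pt)=-1$, we get $\|F\|\leqslant C\,|R(F)+iM(F)|$.
\end{proof}

The constant is uniform for $p\in P$. Moreover, by (A1) and Lemma~\ref{l:path}, we have $(M_P+2\eta r_2)(F)\geqslant0$ for $F\in\cW_{P,p}$. We obtain:

\begin{cor}\label{c:finite}
For $p\in P$ and $0\neq F\in\cW_{P,p}$, we have $A_P(F)\geqslant\frac12M_P(F)\geqslant\frac12$. For each $a$, the objects $F\in\bigcup_{p\in P}\cW_{P,p}$ with $A_P(F)\leqslant a$ have finitely many classes.
\end{cor}

\subsection{Walls}

\begin{lem}\label{l:walls}
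Let $p\in P$, and let $F\in\cW_{P,p}$ have class $\gamma\neq0$.
\begin{enumerate}
\item[(a)] If $F$ is simple in $\cW_{P,p}$, then $F$ is $\sigma_{P,p'}$-stable for all $p'$ near $p$.
\item[(b)] For small $\epsilon>0$, the object $F$ is semistable at $p\pm\epsilon v(\gamma)$ if and only if $F\in\fM_p^\pm(\gamma)$.
\end{enumerate}
Moreover, a segment of $P$ on which $R(\gamma)=0$ can be subdivided into finitely many intervals $[p',p'']$, oriented by $v(\gamma)$, such that $\fM^+_{p'}(\gamma)=\fM_{p}(\gamma)=\fM^-_{p''}(\gamma)$ for all $p\in(p',p'')$.
\end{lem}

\begin{proof}
For every $R$ admissible with $M_P$, the HN property shows that $R$ is bounded below on the subobjects of $F$. Apply this to $R_p\pm\epsilon e_j$, where $(e_j)$ is a basis of $\Hom(\Lambda,\R)$. We find $c,C>0$ such that $R_{p'}(F')\geqslant c\|F'\|-C$ for all subobjects $F'$ and all $p'$ near $p$. So only finitely many classes of subobjects matter near $p$. Those with $R_p(F')>0$ do not destabilize $F$ nearby. Those with $R_p(F')=0$ are the subobjects of $F$ in $\cW_{P,p}$. This proves (a), and (b) follows from \eqref{e:v}.

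The points of the segment at which a given object of class $\gamma$ is semistable form a closed interval. By (b), at an endpoint of this interval interior to the segment, the object has a subobject in $\cW$ whose class $\gamma'$ is not proportional to $\gamma$. By Corollary~\ref{c:finite}, there are finitely many possible $\gamma'$, and each $R(\gamma')$ vanishes at one point of the line. We subdivide at these points.
\end{proof}

\section{Gluing}\label{s:glue}

\subsection{Comparison of hearts}
Let $(R,M)$ be admissible. Consider the connected component of $M$ in the set of polarizations admissible with $R$. A \emph{limit} of $(R,M)$ is a point of the closure of this component in $\Hom(\Lambda,\R)$.

Let $X'$ be $X$ or $X^+$, and let $Z\subset X_0$ be closed. Let $\Psi\colon D^b(X)\to D^b(X')$ be an equivalence which restricts to the identity on the common open subset $X\setminus Z$. We use $\Psi$ to identify the two categories and their lattices. Let $(R,M)$ on $X$ and $(R,M')$ on $X'$ be admissible, with $M$ and $M'$ integer valued. Denote the associated categories by $\cA,\cW$ and $\cA',\cW'$.

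\begin{prop}\label{p:compare}
Suppose that:
\begin{enumerate}
\item[(i)] some bounded heart $\cS$ of $D^b_Z(X)$ is contained in both $\cA$ and $\cA'$;
\item[(ii)] there are common limits $M^0,M^1$ of $(R,M)$ and $(R,M')$ which vanish on $D_Z^b(X)$, such that $M^1-M^0$ is positive on every sheaf whose support outside $Z$ has dimension two.
\end{enumerate}
Then $\cA=\cA'$, and hence $\cW=\cW'$.
\end{prop}

\begin{proof}
\emph{Step 1.} We show that
\begin{equation}\label{e:vanish}
\Hom(\cA,\cA'[k])=0\ \text{ for }k\leqslant-2\,,\qquad \Hom(\cW[1],\cA'[-1])=0\,.
\end{equation}
Let $f\colon F\to F'[k]$ be a morphism of either kind. The cohomology sheaves of $F$ lie in degrees $\leqslant j$, where $j=0$ in the first case and $j=-1$ in the second. Those of $F'[k]$, computed on $X'$, lie in degrees $\geqslant-2-k\geqslant j$. So if $f$ is non-zero on $X\setminus Z$, it induces there a non-zero map $\cH^jF\to\cH^{-2}F'$.

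Let $G$ be the image of this map. It is pure of dimension two on $X\setminus Z$. It extends to a quotient of $\cH^jF$ on $X$, and to a subsheaf of $\cH^{-2}F'$ on $X'$. The functions $M^0$ and $M^1$ do not depend on the extension.

The sheaf $\cH^jF$ is $\cH^0$ of an object of $\cU$ or of $\cW$. By Lemma~\ref{l:path}(a), every limit of $(R,M)$ is nonnegative on its quotients. The sheaf $\cH^{-2}F'$ is $\cH^{-1}$ of an object of $\cV'$. By Lemma~\ref{l:path}(b), every limit of $(R,M')$ is nonpositive on its subsheaves. Hence $M^0(G)=M^1(G)=0$, which contradicts (ii).

So $f$ vanishes in $D^b(X\setminus Z)=D^b(X)/D^b_Z(X)$. It therefore factors as $F\to K\to F'[k]$ with $K\in D^b_Z(X)$. Let $K_{\leqslant0}\to K\to K_{\geqslant1}$ be the truncation triangle for $\cS$. Since $\cS\subset\cA$, the map $F\to K$ lifts to $K_{\leqslant0}$. Since $\cS\subset\cA'$ and $k<0$, every map $K_{\leqslant0}\to F'[k]$ is zero. Thus $f=0$. By symmetry, \eqref{e:vanish} also holds with the two sides exchanged.

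\emph{Step 2.} By Step 1, the objects of each of the two hearts have cohomology in degrees $-1,0,1$ with respect to the other heart. Let $F\in\cA$, and let $G\in\cA'$ be its $\cA'$-cohomology in degree $-1$. There is a triangle $G[1]\to F\to F''$, where $F''$ lies in $\cA'$-degrees $\geqslant0$, and hence in $\cA$-degrees $\geqslant-1$. So $G[1]$ lies in $\cA$-degrees $\geqslant0$. It also lies in $\cA$-degrees $\leqslant0$, because $G\in\cA'$. Thus $G[1]\in\cA$.

As $R\leqslant0$ on both hearts, we get $R(G)=0$, that is, $G\in\cW'[1]$. The identity of $G$ is then a morphism from an object of $\cW'[1]$ to an object of $\cA[-1]$. By Step 1, $G=0$.

So $\cA$ lies in $\cA'$-degrees $\geqslant0$, and by symmetry $\cA'$ lies in $\cA$-degrees $\geqslant0$. The two bounded t-structures coincide.
\end{proof}

\subsection{The edges}
Write $\cA_{n,p}$ for the heart $\cA$ attached to $(R_p,M_n)$, where $p$ is near $P_n$.

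\begin{lem}\label{l:simples}
Let $\cS$ be $\cS_n$ or one of the $\cS_\bk$. If $R_p$ is negative on the simple objects of $\cS$, then $\cS\subset\cA_{n,p}$.
\end{lem}

\begin{proof}
The objects $\cO(n+1)$, $\cO(n)[1]$ and $\cO_{C_i}(j)$ lie in $\cB_{M_n}$ and have $M_n=1$. They receive no non-zero map from an object with $M_n=0$. This is clear for the sheaves, which are pure of positive dimension. For $\cO(n)[1]$, note that $\cO(n)$ has depth two, so that $\Ext^1$ from a skyscraper sheaf to it vanishes. Also $\cO(n)$ is slope stable of negative slope, so it receives no map from a semistable sheaf of slope $0$.

Since $M_n$ is integer valued, these objects are stable. Each of them lies in $\cU$ if it has $R_p<0$, and in $\cV$ otherwise. Finally, $\Omega^1(n+2)$ is slope stable with $M_n=0$, so $\Omega^1(n+2)[1]\in\cU$. Thus all simple objects of $\cS$ lie in $\cA_{n,p}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:stab}(2)]
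We apply Proposition~\ref{p:compare} to each kind of edge.

\emph{Vertical edges.} Here $x=n$ and $y>-n^2/2$. Take $\Psi=\mathrm{id}$ and $Z=\emptyset$. For $|s-n|\leqslant\frac12$ we have
\[ y+xs-\psi(s)=y+\tfrac12n^2+\tfrac12|s-n|>0\,. \]
By Lemma~\ref{l:bog}, the segment from $M_{n-1}$ to $M_n$ consists of polarizations admissible with $R_p$. We take $M^0=M_n$ and $M^1=M_n+\epsilon r$.

\emph{Inner edges.} Take $\Psi=T_n$, $Z=S_1$ and $\cS=\cS_n$. On an inner edge minus its node, all $\theta^n_j$ are positive. By \eqref{e:cyc} we have $T_n\cS_n=\cS_{n-1}$, so (i) follows from Lemma~\ref{l:simples}. Letting $t\to\frac13$ in (A1), for $P_n$ and for $P_{n-1}$, gives the limits
\begin{equation}\label{e:lim1}
M^0=d-\tfrac13\delta\,,\qquad M^1=M^0+r_2\,.
\end{equation}
They vanish on $K(S_1)$, so they are preserved by $T_n$ and satisfy (ii).

\emph{Equatorial edges.} Take $\bk=\bk(x)$, $\Psi=\Psi_\bk$, $Z=\bigcup C_i$ and $\cS=\cS_\bk$. Since $p$ is not a node, (i) follows from Lemma~\ref{l:simples} and \eqref{e:flopsimple}. Both $y$ and $y^+$ are $L/2+O(1)$. Letting $t\to0$ in (A3), on $X$ and on $X^+$, with $(s,u)=(0,0)$ and $(s,u)=(-1,2)$, gives the limits
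\begin{equation}\label{e:lim2}
M^0=d\,,\qquad M^1=d+r\,.
\end{equation}
They are preserved by $\Psi_\bk$ according to \eqref{e:flopcharge}, and they satisfy (ii).
\end{proof}

\subsection{The nodes}

\begin{proof}[Proof of Theorem~\ref{t:stab}(3)]
Let $p$ be a node of $P_n$. The vanishing object $V$ lies in $\cW_{P_n,p}$ by the proof of Lemma~\ref{l:simples}. At a cap node, take $Z=S_1$, $\cS=\cS_n$ and the limits \eqref{e:lim1}. At a flop node, take $Z=\bigcup C_i$, $\cS=\cS_{\bk(x)}$ and the limits \eqref{e:lim2}.

In both cases $M^0$ and $M^1$ vanish on $\Gamma_p$. At a flop node this is clear. At a cap node, $R_p$ takes rational values on $K(S_1)$. So any $\gamma\in\Gamma_p$ can be written $\gamma_0+\gamma_1$, with $\gamma_0\in(\Lambda_0)_\Q$, $\gamma_1\in K(S_1)_\Q$ and $R_p(\gamma_1)=0$. Then $\varpi(\gamma_0)=0$, so $\gamma=\gamma_1$.

Let $F$ be a simple object of $\cW_{P_n,p}$. By Lemma~\ref{l:path}, we have $M^j(\cH^0F)\geqslant0\geqslant M^j(\cH^{-1}F)$ for $j=0,1$. As $M^j(F)=0$, all four numbers vanish. Considering $M^1-M^0$, we see that the support of $F$ has dimension at most one outside $Z$. Since $M^0$ is positive on every curve of $X_0$ not contained in $Z$, this support is finite outside $Z$. As $F$ is indecomposable and is not a zero-dimensional sheaf, it is supported on $Z$.

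Choose $p'$ close to $p$ such that $R_{p'}$ is negative on all simple objects of $\cS$. By Lemma~\ref{l:walls}(a), either $F$ or $F[1]$ lies in $\cA_{n,p'}$. By Lemma~\ref{l:simples}, we have $\cA_{n,p'}\cap D^b_Z(X)=\cS$. So a shift of $F$ lies in $\cS$.

Now $R_p\leqslant0$ on the simple objects of $\cS$, with equality for only one of them, which is a shift of $V$. Since $R_p(F)=0$, this is the only composition factor. As $\Ext^1(V,V)=0$, we conclude that $F=V$, and that every object of $\cW_{P_n,p}$ is a direct sum of copies of $V$.
\end{proof}

\section{End of the proof of Theorem \ref{t:main}}\label{s:end}

For $p\in B^\circ$ and $0\neq\gamma\in\Gamma_p$, let $\mathsf H(p,\gamma)$ be the following assertion: the sets $\fM_p(\gamma)$ and $\fM_p^\pm(\gamma)$ are constructible, and $\overline\Omega^\pm_p(\gamma)=(-1)^{|\partial\gamma|+1}N_p^\pm(\gamma)$ for every integration map. By Theorem~\ref{t:stab}(2), this assertion does not depend on the polygon in which it is read.

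We argue by induction on
\[ a_p(\gamma)=\min_{P\ni p}A_P(\gamma)\,. \]
Consider the additive semigroup generated by the numbers $A_P(\gamma')$, where $P$ is a polygon and $\gamma'$ is the class of a tropical disc ending in $P$, or of a non-zero object of $\cW_{P,p'}$ with $p'\in P$. By Lemma~\ref{l:tropfinite} and Corollary~\ref{c:finite}, it consists of positive numbers, and it has finitely many elements below any bound. If $a_p(\gamma)$ does not belong to it, then $\fM_p(\gamma)$ is empty and both sides of the equality vanish. So the induction is well-founded. Put $a=a_p(\gamma)$, and assume $\mathsf H(p',\gamma')$ whenever $a_{p'}(\gamma')<a$.

\subsection{Following the ray backwards}
Choose $P\ni p$ with $A_P(\gamma)=a$. By Lemma~\ref{l:convex}, it contains $p-\epsilon v(\gamma)$. Follow the line from $p$ in the direction $-v(\gamma)$, up to the first point $p_0$ which is a node or after which the line leaves $P$.

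By Lemmas~\ref{l:walls} and~\ref{l:tropfinite}, we can subdivide this segment by points $p_0,p_1,\dots,p_l=p$ such that
\begin{equation}\label{e:prop}
\fM^+_{p_{j-1}}(\gamma')=\fM^-_{p_j}(\gamma')\,,\qquad N^+_{p_{j-1}}(\gamma')=N^-_{p_j}(\gamma')
\end{equation}
for all classes $\gamma'=c\gamma$ with $0<c\leqslant1$. (At a node, $\fM^+$ and $N^+$ are defined in $P$ by the same formulas as elsewhere.) The induction hypothesis applies at $p_1,\dots,p_l$ to every class $\gamma'$ with $A_P(\gamma')<a$.

We first check that $\fM^+_{p_0}(\gamma)$ is constructible and that the equality holds for $\overline\Omega^+_{p_0}(\gamma)$. If $p_0$ is not a node, then $a_{p_0}(\gamma)<a$ by Lemma~\ref{l:convex}, and the induction hypothesis applies.

Suppose that $p_0$ is a node, with vanishing object $V$. If $\gamma$ is not a positive multiple of $[V]$, then both sides vanish, by Theorem~\ref{t:stab}(3) and the definition of a tropical disc. Otherwise, we have $\fM^+_{p_0}(k[V])=\{V^{\oplus k}\}$. By (I3) and Euler's identity,
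\begin{align*}
\sum_{k\geqslant0}I(\{V^{\oplus k}\})\,\hat x^{k[V]}&=\sum_{k\geqslant0}\frac{q^{k/2}\,\hat x^{k[V]}}{(1-q)\cdots(1-q^k)}\\
&=\exp\Big(-\sum_{k\geqslant1}\frac{\hat x^{k[V]}}{k\,(q^{k/2}-q^{-k/2})}\Big)\,.
\end{align*}
So $\overline\Omega^+_{p_0}(k[V])=1/(k[k]_q)$. Since $\partial V$ is primitive, this is $(-1)^{k+1}$ times the weight of a leaf, as required.

\subsection{Crossing a vertex}
By \eqref{e:prop}, it remains to prove the following for $p'=p_j$ with $j\geqslant1$: if $\fM^-_{p'}(\gamma)$ is constructible and the equality holds for $\overline\Omega_{p'}^-(\gamma)$, then $\mathsf H(p',\gamma)$ holds.

There are finitely many ways to write $\gamma=\gamma_1+\gamma_2$ with $\gamma_1,\gamma_2$ classes of non-zero objects of $\cW_{p'}$, and in each of them $A_P(\gamma_i)<a$. By induction, the stack $\fM_{p'}(\gamma_1)*\fM_{p'}(\gamma_2)$ has finite type, so its image in $\fM$ is constructible.

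An object of $\fM_{p'}(\gamma)$ which lies in none of these images is simple, and so it belongs to $\fM^-_{p'}(\gamma)$. Hence $\fM_{p'}(\gamma)$ is constructible. The subset $\fM_{p'}^+(\gamma)$ is the complement of the images with $\langle\gamma_1,\gamma_2\rangle<0$, so it is constructible too.

The classes of non-zero objects of $\cW_{p'}$ lie in the open half-plane $A_P>0$ of $\Gamma_{p'}$, whose rays are totally ordered by the sign of $\langle-,-\rangle$. The sets $\fM^-_{p'}$ and $\fM^+_{p'}$ consist of the semistable objects for this order and for the opposite order. Since $\cW_{p'}$ has finite length, each object has a unique HN filtration for each of the two orders. By (I1) and (I2), $I(\fM_{p'}(\gamma))$ is therefore the coefficient of $\hat x^\gamma$ in both of the products
\[ \prod_\ell^{\rightarrow}\Big(1+\sum_{\gamma'\in\ell}I(\fM^-_{p'}(\gamma'))\hat x^{\gamma'}\Big)\qquad\text{and}\qquad
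\prod_\ell^{\leftarrow}\Big(1+\sum_{\gamma'\in\ell}I(\fM^+_{p'}(\gamma'))\hat x^{\gamma'}\Big)\,, \]
ordered as in \eqref{e:consistent}. Only $\gamma$ itself and classes with $A_P<a$ contribute to this coefficient.

Equating the two coefficients expresses $\overline\Omega^+_{p'}(\gamma)-\overline\Omega_{p'}^-(\gamma)$ in terms of the $\overline\Omega^\pm_{p'}(\gamma')$ with $A_P(\gamma')<a$. By \eqref{e:consistent}, the numbers $(-1)^{|\partial\gamma'|+1}N^\pm_{p'}(\gamma')$ satisfy the same relation. This gives the equality for $\overline\Omega^+_{p'}(\gamma)$ and completes the induction.

The second formula of Theorem~\ref{t:main} now follows from \eqref{e:gwtrop}. \qed

\section{One-dimensional sheaves}\label{s:curves}

Let $\beta$ be a curve class on $X$ which is contracted by $X\to\PP^1$ and satisfies $S_1\cdot\beta\neq0$. Consider the projective moduli space of stable one-dimensional sheaves on $X$ of class $\beta$ and Euler characteristic $1$. Its virtual count is the genus zero Gopakumar--Vafa invariant of \cite{Kat}.

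Such a sheaf has connected support. Since $S_1\cdot\beta\neq0$, this support lies in $X_0$. The moduli space is therefore a finite disjoint union of loci $\cM_\gamma$, indexed by classes $\gamma\in\Lambda$ with $\partial\gamma=(0,-S_1\cdot\beta)$. We write $\Omega(\cM_\gamma)$ for the weight polynomial of the compactly supported cohomology of the DT sheaf on $\cM_\gamma$.

\begin{thm}\label{t:curves}
For each such $\gamma$, there are a period $\varpi$ and a point $p\in B^\circ$ such that $\fM_p(\gamma)$ is the set of sheaves in $\cM_\gamma$. For $q=e^{i\hbar}$, we have
\[ \Omega(\cM_\gamma)=(-1)^{S_1\cdot\beta+1}\,2\sin\Big(\frac\hbar2\Big)\sum_{g\geqslant0}N_g(p,\gamma)\,\hbar^{2g-1}\,, \]
where the series on the right is the finite sum \eqref{e:disc}.
\end{thm}

\begin{proof}
Choose a polarization $N$ with $N(\gamma)=1$, and put $R=N-\chi$. Then $R(\pt)=-1$ and $R(\gamma)=0$. Since $\gamma\notin\Lambda_0$, we can choose $N$ so that $R$ is injective on $\Lambda_0$. A sheaf of class $\gamma$ is stable exactly when all its proper subsheaves have $\chi\leqslant0$. This holds exactly when all its subsheaves have $R\geqslant0$.

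Take $\varpi_*=R|_{\Lambda_0}$. There is a unique $x$ such that $R_{(x,y)}$ agrees with $R$ on sheaves of dimension at most one, for all $y$ and $L$. Put $n=\lfloor x\rfloor$ and $a=M_n(\gamma)>0$. Take $L$ large and generic, and let $p=(x,y)\in P_n$, with $y$ generic and close to $L/4$. Then $\Gamma_p=\Z\gamma$.

By (A3), the polarizations $M_n-ur$ with $0\leqslant u\leqslant a$ are admissible with $R_p$. Let $U\in\cB_{M_n}$ satisfy $M_n(U)\leqslant a$, and suppose that $R_p\leqslant0$ on all its quotients. Lemma~\ref{l:path}(a) gives $\cH^0U\in\cT_{M_n-ar}$. If $r(\cH^0U)$ were positive, we would get $M_n(U)\geqslant M_n(\cH^0U)>a$. Hence $r(\cH^0U)=0$.

Apply this first to an object $F\in\fM_p(\gamma)$. Since $r(\gamma)=0$, we find that $\cH^{-1}F=0$. So $F$ is a one-dimensional sheaf. Its subsheaves are subobjects in $\cB_{M_n}$, so it is stable.

Conversely, let $F\in\cM_\gamma$, and let $U$ be its largest subobject in $\cU$. Then $U$ is a sheaf, and $r(U)=0$ by the above. The sheaf kernel of $U\to F$ lies in $\cF_{M_n}$, so it vanishes. Thus $U$ is a subsheaf of $F$ and $R_p(U)\geqslant0$, which forces $U=0$. Hence $F\in\fM_p(\gamma)$.

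The corresponding stack is $\cM_\gamma\times B\mathbb G_m$, so
\[ I(\fM_p(\gamma))=-\frac{\Omega(\cM_\gamma)}{q^{1/2}-q^{-1/2}}\,. \]
As $\gamma$ is primitive, this says that $\overline\Omega_p^-(\gamma)=\Omega(\cM_\gamma)$, and Theorem~\ref{t:main} gives the formula.
\end{proof}

\end{document}
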